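\documentclass[11pt]{amsart}
\usepackage{amssymb, enumitem, hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dv}{\operatorname{div}}
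\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title{Quasimaps from a disc and a converse to the toric mirror theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Givental's mirror theorem computes the quantum cohomology of a toric Fano manifold $Y$ from its fan. We prove a converse when every invariant prime divisor of $Y$ is nef or fixed, for instance when $Y$ has no small contraction: a Fano manifold with the quantum cohomology and Chern classes of $Y$ is isomorphic to $Y$. Hence $Y$ is the only Fano manifold in its symplectic deformation class. For the proof we attach an $I$-function to each cylinder in the arc space, and bound log discrepancies by counting its zeros.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A mirror theorem starts from a presentation of a variety as a GIT quotient. It produces a hypergeometric series, the $I$-function, which computes genus zero Gromov--Witten invariants. Givental \cite{G3} proved such a theorem for toric manifolds, Brown \cite{B} for toric fibrations, and Oh \cite{Oh} for split partial flag bundles. Ciocan-Fontanine and Koto \cite{CFK} have removed the splitting assumption from the last result.

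In each case the factors of the series display the weights of the presentation. So it is natural to ask whether the presentation can be recovered. {\em Is a variety with the $I$-function of a GIT quotient isomorphic to that quotient?} Since Gromov--Witten invariants are symplectic invariants, a positive answer means that the symplectic structure determines the complex structure.

Two examples limit what can be expected. The Hirzebruch surfaces $\mathbb F_0$ and $\mathbb F_2$ have the same invariants, so we restrict to Fano manifolds. For flag manifolds the answer is negative even then, because $\PP(T_{\PP^3})$ has a non-homogeneous Fano degeneration; see \cite{WW}, and \cite{PP} for an example of Picard number one. In this paper we give a positive answer for a large class of toric Fano manifolds.

\subsection*{Gromov--Witten invariants}
Let $X$ be a complex Fano manifold of dimension $n$ and Picard number $\rho$, and put $c_1=c_1(X)$. Curve classes are taken modulo torsion. The small $J$-function is
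$$
J_X\ =\ 1+\sum_{\beta\neq0}Q^\beta\,\mathrm{ev}_*\left(\frac{[\overline{\cM}_{0,1}(X,\beta)]^{vir}}{z(z-\psi)}\right).
$$
It is determined by the three-point genus zero invariants through the quantum differential equation. Its component in $H^0(X)$ is the {\em quantum period}
$$
G_X\ =\ \sum_\beta N_\beta\,Q^\beta z^{-c_1\cdot\beta},\qquad N_0=1,\quad N_\beta=\langle\psi^{c_1\cdot\beta-2}[pt]\rangle_{0,1,\beta}.
$$

\subsection*{Mirror theorem}
Let $Y$ be a toric Fano manifold. Let $v_1,\dots,v_N$ be the primitive generators of the rays of its fan, and $D_1,\dots,D_N$ the classes of the invariant prime divisors. We always write $d_i=D_i\cdot\beta$. Givental's theorem \cite{G3} says that $J_Y$ equals
\begin{equation}\label{IY}
I_Y\ :=\ \sum_\beta Q^\beta\prod_{i=1}^N\frac{\prod_{k\le0}(D_i+kz)}{\prod_{k\le d_i}(D_i+kz)}.
\end{equation}
In particular $N_\beta=1/\prod_i d_i!$ if all $d_i\ge0$, and $N_\beta=0$ otherwise.

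\subsection*{The main result}
We call $D_i$ {\em fixed} if $h^0(Y,kD_i)=1$ for all $k\ge0$. Equivalently, the $v_j$ with $j\ne i$ positively span the whole space. We impose the condition
\begin{equation}\label{star}\tag{$*$}
\text{each $D_i$ is nef or fixed.}
\end{equation}
It holds whenever $Y$ has no small extremal contraction. Indeed, a non-nef $D_i$ is then the exceptional divisor of an extremal contraction. So \eqref{star} holds for every toric Fano manifold of dimension at most three. It also holds for the del Pezzo varieties with rays $\pm e_1,\dots,\pm e_n,\pm\sum e_i$ ($n$ even), and it is preserved by products.

\begin{Thm}\label{Main}
Let $Y$ be a toric Fano manifold satisfying \eqref{star} and let $X$ be any Fano manifold. Suppose that an isomorphism of graded rings $H^*(Y,\ZZ)\cong H^*(X,\ZZ)$ preserves the Chern classes and the three-point genus zero Gromov--Witten invariants in every curve class. Then it is induced by an isomorphism $X\cong Y$.

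In particular, a Fano manifold which is symplectically deformation equivalent to $Y$ is isomorphic to $Y$.
\end{Thm}

The second assertion follows from the first by \cite{LT}. No group action and no special metric on $X$ is assumed. I have not been able to remove \eqref{star}; Remark \ref{limit} explains the obstacle.

\subsection*{$I$-functions with conditions on jets}
Let $J_rX$ be the space of $r$-jets of $X$, with the $\CC^*$-action which rescales the parameter. By a {\em cylinder} we mean an irreducible closed $\CC^*$-invariant subvariety $C\subset J_rX$, identified with its preimages in the higher jet spaces. It has a class $[C]\in H^*_{\CC^*}(J_rX,\QQ)=H^*(X,\QQ)[z]$. For an effective $\QQ$-divisor $B$, let $\ord_C(B)$ be its order along a general arc in $C$.

For $M\in H^2(X,\QQ)$, let $\nabla_M$ be the operator on series in $Q$ which multiplies the coefficient of $Q^\beta$ by $M+(M\cdot\beta)z$. A polynomial $P\in\Sym H^2(X,\QQ)[z]$ then defines an operator $P(\nabla,z)$.

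\begin{Thm}\label{Jets}
Let $X$ be a Fano manifold such that $H^*(X,\QQ)$ is generated by $H^2$. To each cylinder $C$ one can attach a series
$$
I(C)\ =\sum_{\beta\in\NE(X)}Q^\beta I_\beta(C),\qquad I_\beta(C)\in H^*(X,\QQ)[z,z^{-1}],
$$
with the following properties. Write $I:=I(X)$.
\begin{enumerate}
\item $I_0(C)=[C]$, and this class is non-zero.
\item If $B$ is an effective $\QQ$-divisor with $B\cdot\beta<\ord_C(B)$, then $I_\beta(C)$ is supported on $B$. If several divisors satisfy this inequality, it is supported on their intersection.
\item $I(C)=\sum_{\gamma\in\NE(X)}Q^\gamma P_\gamma(\nabla,z)\,I$, where the sum is finite and $P_\gamma$ is homogeneous of degree $\codim C-c_1\cdot\gamma$.
\item The component of $I$ in $H^0(X)$ is $G_X$.
\end{enumerate}
\end{Thm}

Here is how this gives Theorem \ref{Main}. We first show $I=I_Y$. Then (3) and \eqref{star} imply that $I(C)$ is encoded by a single polynomial of degree $\codim C$. By (2), a suitable divisor $B_i$ in the class $D_i$ gives this polynomial $\ord_C(B_i)$ linear factors. Therefore
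$$
\codim C\ \ge\ \sum_i\ord_C(B_i),
$$
which says that $(X,\sum B_i)$ is log canonical. Vanishing theorems allow us to construct the $B_i$ one at a time. Finally, a log Calabi--Yau pair with $n+\rho$ boundary components is toric \cite{BMSZ}.

\subsection*{Plan of the paper}
We construct $I(C)$ in Section \ref{Disc} and complete the proof of Theorem \ref{Jets} in Section \ref{Rel}. Section \ref{Comp} compares the cones of divisors and the $I$-functions of $X$ and $Y$. Theorem \ref{Main} is proved in Section \ref{Bdry}, and Section \ref{App} gives applications.

\subsection*{Earlier work and the new ingredients}
For $Y=\PP^n$, Theorem \ref{Main} is contained in the theorem of Kobayashi and Ochiai \cite{KO}. Bien and Brion \cite{BB} showed that toric Fano manifolds are rigid under small deformations. Such a statement does not control limits, as the two homogeneous examples above show. Nor does it say anything about a Fano manifold which is related to $Y$ only symplectically.

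The idea that holomorphic discs form a cycle in the loop space whose localisation is an $I$-function is Givental's \cite{G1}. It was developed for toric varieties by Iritani \cite{Ir} and by Arkhipov and Kapranov \cite{AK}. The finite dimensional counterpart is quasimap theory \cite{CKM}. These constructions use a given GIT presentation. We have none for $X$, so we take the closure of the locus without base points in place of a virtual class. Lemma \ref{Fact} is an analytic version of the local structure theorem of Grinberg, Kazhdan and Drinfeld \cite{GK,Dr}. The positivity in Proposition \ref{Period} is essentially due to Wu \cite[Theorem 1.3]{Wu}, who credits a preprint of OpenAI for pseudoindex at least two. We use the same dimension count.

The new ingredients are Theorem \ref{Jets} and its use to bound log discrepancies. One input, the existence of free curves on klt Fano varieties, comes from the recent preprints \cite{Xu,CT}. It is not needed if $Y$ has no small contraction (Remark \ref{noXu}).

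\section{Quasimaps from a disc}\label{Disc}

In this section we define $I(C)$ and prove (1) and (2) of Theorem \ref{Jets}. Analytic spaces carry their reduced structure.

\subsection{Quasimaps and flows}
Choose a basis $L_1,\dots,L_\rho$ of $\Pic X$ consisting of very ample line bundles. Put $V_a=H^0(X,L_a)^\vee$, $V=\bigoplus V_a$ and $\mathbf T=(\CC^*)^\rho$. Let $W^\circ\subset V$ be the $\mathbf T$-torsor over $X\subset\prod\PP(V_a)$, and let $W$ be its closure. A section of a line bundle on $X$ is a homogeneous function on $W^\circ$. A curve class $\gamma$ gives a cocharacter $t^\gamma=(t^{L_a\cdot\gamma})_a$ of $\mathbf T$.

For a compact domain $K\subset\CC$ with smooth boundary, let $\Hol(K,V)$ be the Banach space of maps which are holomorphic inside $K$ and $\frac12$-H\"older on $K$. The space of {\em quasimaps} is
$$
\cQ(K)\ :=\ \{x\in\Hol(K,V)\ :\ x(K)\subset W,\ x(\partial K)\subset W^\circ\}.
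$$
Near $p\in K$ we can write $x=(t-p)^\gamma x'$ with $x'(p)\in W^\circ$. If $\gamma\neq0$, we call $p$ a {\em base point of class $\gamma$}. The image of $x'(p)$ in $X$ is the {\em residual point}.

Fix a finite set $\Xi$ of $\mathbf T$-homogeneous polynomial vector fields on $V$ which are tangent to $W$, span $TW^\circ$, and vanish wherever one of the components in $V_a$ vanishes. For small holomorphic functions $h=(h_\xi)_{\xi\in\Xi}$, let $\Phi_h(x)(t)$ be the image of $x(t)$ under the time one flow of $\sum h_\xi(t)\xi$. We fix an integer $r$ and require $h=O(t^{r+1})$ whenever $0$ is in the domain. We call $\Phi_h$ a {\em flow}. Flows preserve $\cQ(K)$, the base points with their classes, and the $r$-jet at $0$.

\subsection{Factorisation}

\begin{Lemma}\label{Fact}
Let $K$ be a closed disc about $0$ and let $x\in\cQ(K)$. Let $p_0=0,p_1,\dots,p_m$ be distinct interior points which include all base points of $x$. Let $K_j$ be sufficiently small closed discs about them. There are finite dimensional analytic germs $S_j\subset\cQ(K_j)$ at $x|_{K_j}$, depending only on $x|_{K_j}$, and an isomorphism of germs
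$$
(\cQ(K),x)\ \cong\ S_0\times\cdots\times S_m\times(\text{a Banach space}).
$$
The quasimap with coordinates $(s_0,\dots,s_m,b)$ restricts on $K_j$ to the image of $s_j$ under a flow.
\end{Lemma}

\begin{proof}
Choose $\xi_1,\dots,\xi_{n+\rho}\in\Xi$ which are independent at $x(t)$ for $t\in K_j\setminus\{p_j\}$. Let $E\subset\Hol(K_j,V)$ consist of the maps $\sum h_i\xi_i(x)$, with $h=O(t^{r+1})$ if $j=0$. The Smith normal form over $\CC\{t-p_j\}$ gives the following for small $K_j$. The space $E$ has a closed complement $E'$. It has finite codimension in the kernel of the linearised equations of $W$, and the image of these equations is closed and complemented.

Hence $(h,e')\mapsto\Phi_h(x+e')$ is a local isomorphism onto $\Hol(K_j,V)$. Since flows preserve quasimaps, every quasimap near $x|_{K_j}$ is uniquely of the form $\Phi_h(s)$ with $s$ in
$$
S_j\ :=\ \cQ(K_j)\cap(x+E').
$$
The linearised equations have finite dimensional kernel on $E'$. So $S_j$ is finite dimensional by the implicit function theorem.

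Let $\Omega$ be $K$ with the interiors of the $K_j$ removed. A quasimap on $K$ near $x$ is now the same as a collection $(s_j,h_j)_j$ and a holomorphic map $g:\Omega\to W^\circ$ such that $\Phi_{h_j}(s_j)=g$ on each $\partial K_j$. This is an equation in the Banach manifold of loops in $W^\circ$. Its linearisation in $(h_j,g)$ is the \v Cech differential of a vector bundle on the disc $K$, so it is surjective with complemented kernel. The implicit function theorem, with the $s_j$ as parameters, finishes the proof.
\end{proof}

For a cylinder $C\subset J_rX$, let $\Theta(C)\subset\cQ(K)$ be the closure of the set of quasimaps without base points whose $r$-jet at $0$ lies over $C$. It is invariant under flows. In the coordinates of Lemma \ref{Fact},
\begin{equation}\label{prod}
\Theta(C)\ =\ \Theta_0\times S_1'\times\cdots\times S_m'\times(\text{a Banach space}).
\end{equation}
Here $\Theta_0\subset S_0$ is defined in the same way as $\Theta(C)$, and $S_j'\subset S_j$ is the closure of the locus without base points. These are analytic sets. The quasimaps without base points form a Banach manifold, on which the jet map to $J_rX$ is a submersion. We extend $\Theta$ linearly to cycles.

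\begin{Lemma}\label{Bubble}
If $x\in\Theta(X)$ has a base point of class $\gamma$, then $\gamma$ is represented by a connected union of rational curves through the residual point. In particular $c_1\cdot\gamma\ge1$.
\end{Lemma}

\begin{proof}
By \eqref{prod}, $x$ is the special member of a one-parameter analytic family whose other members have no base points. This family is a meromorphic map from a smooth surface to $X$. Resolve it by point blow-ups. The exceptional tree over the base point, with its fibre multiplicities, is the required curve.
\end{proof}

\subsection{The series $I(C)$}
Let $\widetilde X$ be the quotient by $\mathbf T$ of the space of pairs $(w,\pi)$, where $w\in W^\circ$ and $\pi:V\to T_wW^\circ$ is a linear projection. It is an affine bundle over $X$. It carries a vector bundle $\cT$ of rank $n+\rho$ with fibre $T_wW^\circ$. For a large integer $R$ put
$$
U\ =\ U_-\oplus U_+,\qquad U_\pm\ =\ \bigoplus_{j=1}^R\cT\,t^{\pm j}.
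$$
The circle acts on $U$ by rotating $t$. We normalise $z$ so that the equivariant Chern roots of $\cT t^{-j}$ are those of $\cT$ plus $jz$.

For $p$ in a small invariant tubular neighbourhood of the zero section, there is a unique loop $u_p$ in $W^\circ$ near $w$ with $\pi(u_p)=w+p$. Let $\DD$ be the closed unit disc and define the analytic subset
$$
\cQ_\beta\ :=\ \{p\ :\ t^\beta u_p\text{ extends to an element of }\cQ(\DD)\}.
$$

If $R$ is large compared with $\beta$ and $r$, then $\cQ_\beta$ is a slice for the flows. To see this, take $\xi_1,\dots,\xi_{n+\rho}\in\Xi$ forming a basis at $w$. By homogeneity, $t^{-\beta}\xi_i(t^\beta w)=t^{k_i}\xi_i(w)$ for some integers $k_i$. To first order, the flows with $h_i=O(t^{R+1-k_i})$ therefore change exactly the Fourier modes of degree greater than $R$. Choose $\pi$ locally as a function of $w$. The inverse function theorem shows that each quasimap near $t^\beta w$ is uniquely of the form $\Phi_h(t^\beta u_p)$, with $p\in\cQ_\beta$ based at a point near $w$.

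So $\Theta(C)$ cuts out an invariant analytic cycle $\Theta_\beta(C)\subset\cQ_\beta$, which has the local structure \eqref{prod} up to smooth factors. By Riemann--Roch,
\begin{equation}\label{dim}
\dim\Theta_\beta(C)\ =\ \dim\widetilde X+(n+\rho)R+c_1\cdot\beta-\codim C.
\end{equation}
Its equivariant class lies in $H^*(X,\QQ)[z]$. We define
$$
I_\beta(C)\ :=\ \frac{[\Theta_\beta(C)]}{e_{S^1}(U_-)},
$$
which is homogeneous of degree $\codim C-c_1\cdot\beta$. It does not depend on $R$. Indeed, on the cycle for $R+1$ the coefficient of $t^{-R-1}$ vanishes, and the coefficient of $t^{R+1}$ cuts out the cycle for $R$ transversally.

The class $I_\beta(C)$ is supported on the set of points $y=[w]\in X$ with $t^\beta w\in\Theta(C)$. By Lemma \ref{Bubble} it vanishes unless $\beta\in\NE(X)$.

\begin{proof}[Proof of Theorem \ref{Jets} (1) and (2)]
For $\beta=0$ there are no base points. The cycle $\Theta_0(C)$ is the preimage of $C$ in $U_+$, so $I_0(C)=[C]$. The variety $C$ is a cone over its image $Z\subset X$, with weights all of one sign. Hence the term of $[C]$ of lowest cohomological degree is a non-zero multiple of $[Z]$. This proves (1).

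For (2) we may assume that $B$ is the divisor of a section $s$. Suppose that $t^\beta w\in\Theta(C)$ and $s(w)\ne0$. For $x$ near $t^\beta w$, the function $s(x(t))$ has winding number $B\cdot\beta$ on $\partial\DD$. We can take such an $x$ with no base points and with jet over $C$. Then $s(x(t))$ is holomorphic and vanishes to order at least $\ord_C(B)$ at $0$. Thus $B\cdot\beta\ge\ord_C(B)$.
\end{proof}

\section{Relations among the $I$-functions}\label{Rel}

In this section we prove (3) and (4) of Theorem \ref{Jets}.

\subsection{The divisor relation}
Let $M$ be a line bundle on $X$ and $f$ a non-zero homogeneous rational section of its pullback to a cylinder $C$. Define the integer $e$ by the requirement that $f$ is an invariant section of the equivariant line bundle with first Chern class $M+ez$.

\begin{Prop}\label{Div}
There are invariant cycles $C_\gamma$ on jet spaces, of codimension $\codim C+1-c_1\cdot\gamma$, such that
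$$
(\nabla_M+ez)\,I(C)\ =\ I(\dv f)+\sum_{0\neq\gamma\in\NE(X)}Q^\gamma I(C_\gamma).
$$
The sum is finite.
\end{Prop}

\begin{proof}
Evaluating $f$ on the jet of $x$ at $0$ gives a meromorphic function $F$ on $\Theta(C)$ which is invariant under flows. On $\Theta_\beta(C)$ it is an invariant section of a line bundle with first Chern class $M+(M\cdot\beta)z+ez$. Also, $\cQ_{\beta-\gamma}$ is the subset of $\cQ_\beta$ where $x$ is divisible by $t^\gamma$. So it is enough to prove an equality of cycles
\begin{equation}\label{cyc}
\dv F\ =\ \Theta(\dv f)+\sum_{\gamma\ne0}t^\gamma\,\Theta(C_\gamma).
\end{equation}

\subsubsection*{Step 1}
In \eqref{prod}, the function $F$ is pulled back from $\Theta_0$. Therefore $\dv F$ is locally the product of a divisor on $\Theta_0$ with the other factors. A general point of any component of $\dv F$ thus has no base point away from $0$.

The components whose general point has no base point at all add up to $\Theta(\dv f)$, because the jet map is a submersion there. Let $Z_\gamma$ be the sum of the components whose general point has a base point of class $\gamma\ne0$ at $0$. By Lemma \ref{Bubble}, only classes $\gamma\in\NE(X)$ occur.

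\subsubsection*{Step 2}
Consider $Z_\gamma$ on the Banach manifold of quasimaps $t^\gamma u$, where $u$ has no base points. We have $t^{-\gamma}\xi(t^\gamma u)=t^k\xi(u)$, with $k\ge0$ depending only on $\xi$ and $\gamma$. Hence there is an $r'$, depending only on $r$ and $\gamma$, such that flows produce every small deformation of $u$ which fixes its $r'$-jet at $0$. The cycle $Z_\gamma$ is invariant under flows and under multiplication by holomorphic maps to $\mathbf T$. So it is locally the pullback of a germ of an analytic cycle on $J_{r'}X$.

By Lemma \ref{Fact}, this germ does not change when the disc is shrunk. Two discs in $X$ with the same $r'$-jet can be joined, after shrinking, by a path of discs with that jet. So the germ depends only on the jet, and the germs glue to an analytic cycle $C_\gamma$ on $J_{r'}X$. The construction commutes with rescaling $t$. Thus $C_\gamma$ is $\CC^*$-invariant, and it is algebraic by Chow's theorem. By Step 1, $Z_\gamma$ and $t^\gamma\Theta(C_\gamma)$ are both the closure of their part on the above manifold, so they are equal.

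This proves \eqref{cyc}. The codimension of $C_\gamma$ is given by \eqref{dim}. It is non-negative for only finitely many $\gamma\in\NE(X)$, since $X$ is Fano.
\end{proof}

Let $\Gamma$ be the monoid of lattice points in a rational polyhedral cone which contains $\NE(X)$ and on which $c_1$ is positive away from $0$. Let $\cL$ be the $\QQ[z][\Gamma]$-module spanned by all the $I(C)$. It is graded by $\deg I(C)=\codim C$, $\deg z=1$ and $\deg Q^\gamma=c_1\cdot\gamma$. By Proposition \ref{Div} it is stable under each $\nabla_M$. Theorem \ref{Jets} (3) follows from the next result, applied to the cone $\NE(X)$.

\begin{Prop}\label{Gen}
Let $P_1,\dots,P_b\in\Sym H^2(X,\QQ)$ be homogeneous polynomials whose images form a basis of $H^*(X,\QQ)$. Then the series $P_j(\nabla)I$ generate $\cL$ over $\QQ[z][\Gamma]$.
\end{Prop}

\begin{proof}
Put $\cL'=\sum_{\gamma\neq0}Q^\gamma\cL$. The equivariant Chow group of $J_rX$ is $A^*(X)_\QQ[z]$. By \cite[Theorem 2.1]{Br}, it is generated over $\QQ[z]$ by the invariant subvarieties, and its relations are given by homogeneous rational functions on them. So by Proposition \ref{Div}, $C\mapsto I(C)$ induces a surjection
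$$
A^*(X)_\QQ[z]\ \longrightarrow\ \cL/\cL'
$$
which turns multiplication by $M$ into $\nabla_M$. By the graded Nakayama lemma, it remains to show that this map factors through cohomology.

Let $\Delta_\beta$ be the closure in $\Theta_\beta(X)\times X$ of the graph of evaluation at $0$, with projections $q_1,q_2$. For $a\in H^*(X,\QQ)$ put
$$
\sigma(a)\ :=\ \sum_\beta Q^\beta\,\frac{q_{1*}(q_2^*a\cap[\Delta_\beta])}{e_{S^1}(U_-)}.
$$
The group $A^k(X)_\QQ$ is spanned by the classes $c_k(E)$ of globally generated bundles $E$, as one sees by twisting with powers of an ample line bundle and interpolating. Let $Z$ be the degeneracy locus of very general sections of $E$ representing $c_k(E)$. Apply Kleiman's transversality theorem to the countably many spaces $\Delta_\beta$. Then $q_2^{-1}Z$ is generically reduced of codimension $k$, and none of its components consists of quasimaps with base points. Hence $I(Z)=\sigma([Z])$, which depends linearly on the cohomology class of $Z$.
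\end{proof}

\subsection{The quantum period}

\begin{Prop}\label{Period}
The component of $I$ in $H^0(X)$ is $G_X$. Moreover, $N_\beta>0$ if $\beta$ is the class of a free rational curve.
\end{Prop}

\begin{proof}
Let $\beta\neq0$. Choose $(w,\pi)$ with $y=[w]$ very general, so that every rational curve through $y$ is free. Let $A$ be the affine variety of polynomial maps $x:\CC\to W$ with $t^{-\beta}x\to w$ as $t\to\infty$. Rescaling $t$ contracts $A$ to the vertex $t^\beta w$. The points of $A$ without base points are the maps $\PP^1\to X$ of class $\beta$ sending $\infty$ to $y$. They form a smooth variety of pure dimension $c_1\cdot\beta$, possibly empty. Let $Z$ be its closure.

Let $A'\subset A$ consist of the quasimaps which have at least one base point, and whose base points all satisfy the conclusion of Lemma \ref{Bubble}. We claim that
\begin{equation}\label{small}
\dim A'\ <\ c_1\cdot\beta.
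\end{equation}
Such a quasimap is given by the positions of its base points, of classes $\gamma_j$, and by a residual map of class $\beta'=\beta-\sum\gamma_j$. The residual map is constant or free, so it depends on $c_1\cdot\beta'$ parameters. A base point with $c_1\cdot\gamma_j\ge2$ adds at most one parameter. The rational curves of anticanonical degree one sweep out a closed subset which misses $y$. So a base point with $c_1\cdot\gamma_j=1$ has only finitely many possible positions. This proves \eqref{small}.

Now restrict $[\Theta_\beta(X)]$ to the fibre of $U_-$ over $(w,\pi)$. For $p$ in this fibre, $u_p$ extends holomorphically outside the disc with value $w$ at $\infty$. So the intersection of the fibre with $\cQ_\beta$ is the germ of $A$ at its vertex. By Lemma \ref{Bubble}, its intersection with $\Theta_\beta(X)$ lies in $Z\cup A'$. It is transverse at a free map $f$, because $H^1(\PP^1,f^*\cT(-1))=0$. By \eqref{small}, the intersection cycle is $[Z]$. Hence the $H^0$-component of $I_\beta$ is the equivariant multiplicity of $Z$ at the vertex. It is a positive multiple of $z^{-c_1\cdot\beta}$ if $Z\ne\emptyset$, since $U_-$ has positive weights.

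On the other hand, consider the stable maps to $X\times\PP^1$ of degree $(\beta,1)$ which have no bubble over $\infty$ and pass through $(y,\infty)$. Replacing the bubbles by base points gives a proper equivariant map from their moduli space to $A$ \cite{G2}. It is an isomorphism over the locus without base points, and the rest maps to $A'$. By \eqref{small}, the virtual class pushes forward to $[Z]$. Virtual localisation \cite{GP} computes its equivariant multiplicity as $\langle[pt]/z(z-\psi)\rangle_{0,1,\beta}=N_\beta z^{-c_1\cdot\beta}$.
\end{proof}

\section{Comparison with the toric manifold}\label{Comp}

From now on $X$ and $Y$ are as in Theorem \ref{Main}, and we identify their cohomology and homology. Thus $D_1,\dots,D_N$ are line bundles on $X$, with $\sum D_i=-K_X$ and $N=n+\rho$. The words {\em nef} and {\em fixed}, applied to an index $i$, refer to $D_i$ on $Y$. A subset of $\{1,\dots,N\}$ is a {\em face} if it spans a cone of the fan. Condition \eqref{star} is not used in this section.

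\subsection{Cones of divisors}

\begin{Lemma}\label{NefL}
We have $\Nef(Y)\subset\Nef(X)$, and hence $\NE(X)\subset\NE(Y)$.
\end{Lemma}

\begin{proof}
Both cones contain $c_1$ in their interiors. If the lemma fails, some rational class $L$ which is ample on $Y$ lies in the interior of a facet of $\Nef(X)$. Let $f:X\to X'$ be the corresponding extremal contraction. Hard Lefschetz holds for $L$ on $H^*(X)=H^*(Y)$, so $f$ is semismall \cite{dCM}. Indeed, a subvariety $Z$ with $2\dim Z-n>\dim f(Z)$ would satisfy $L^{2\dim Z-n}[Z]=0$. Therefore $\dim X\times_{X'}X\le n$.

Let $\beta$ be the class of a contracted rational curve of least anticanonical degree. By bend and break, the evaluation map
$$
\overline{\cM}_{0,2}(X,\beta)\ \longrightarrow\ X\times_{X'}X
$$
is generically finite on each component. The virtual dimension is $n-1+c_1\cdot\beta\ge n$. So each component has the expected dimension, and the virtual class pushes forward to a non-zero effective cycle on $X\times X$. Thus $X$ has a non-zero two-point invariant in class $\beta$. By the divisor equation, so does $Y$. This is impossible, since $L\cdot\beta=0$ and $L$ is ample on $Y$.
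\end{proof}

\begin{Lemma}\label{EffL}
Each $D_i$ is represented on $X$ by an effective $\QQ$-divisor.
\end{Lemma}

\begin{proof}
We recall the description of movable curves on a Fano manifold \cite[\S1.3]{BCHM}. Their cone is polyhedral and dual to the effective cone. For each extremal ray there is a birational contraction $X\dashrightarrow X'$ to a $\QQ$-factorial klt Mori fibre space, such that the ray is spanned by the pullback of a curve in a general fibre.

The general fibre is a klt Fano variety. By \cite[Theorem 1.1]{Xu}, every klt Fano variety has a free rational curve in its smooth locus; see also \cite[Corollary 6.2]{CT}. This curve is free in $X'$. A general deformation avoids any given subset of codimension two, so it lifts to a free curve on $X$ which misses the exceptional divisors. Its class $\beta$ spans the ray. By Proposition \ref{Period} we have $N_\beta>0$. Since $G_X=G_Y$, this forces $D_i\cdot\beta\ge0$ for all $i$.
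\end{proof}

\subsection{The $I$-function of $X$}
Let $\Gamma$ be the monoid of lattice points of $\NE(Y)$. Let $\cD$ be the graded ring of operators generated by $z$, the $\nabla_M$ and the $Q^\gamma$ with $\gamma\in\Gamma$. We write $x_i$ for $D_i$ regarded as an element of $\Sym H^2$, that is, as a linear function on $H_2$. For a polynomial $P(x,z)$, let $P(D+\beta z,z)$ be the cohomology class obtained by substituting $D_i+d_iz$ for $x_i$.

Consider an operator $\sum_\gamma Q^\gamma P_\gamma(\nabla,z)$ in $\cD$ of degree $c$. Let $e_i$ be the least non-negative integer with $e_i+D_i\cdot\gamma\ge0$ for all the $\gamma$ which occur. {\em Note that $e_i=0$ if $i$ is nef.} By \eqref{IY}, applying the operator to $I_Y$ gives the series
\begin{equation}\label{form}
\sum_\beta Q^\beta\,P(D+\beta z,z)\prod_{i=1}^N\frac{\prod_{k\le0}(D_i+kz)}{\prod_{k\le d_i+e_i}(D_i+kz)},
\end{equation}
where
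$$
P(x,z)\ =\ \sum_\gamma P_\gamma(x-\gamma z,z)\prod_{i=1}^N\ \prod_{k=1-D_i\cdot\gamma}^{e_i}(x_i+kz)
$$
is homogeneous of degree $c+\sum e_i$. The $i$-th fraction in \eqref{form} is a unit of $H^*(X,\QQ)[z,z^{-1}]$ if $d_i+e_i\ge0$. Otherwise it is $D_i$ times a unit.

\begin{Prop}\label{Equal}
We have $I=I_Y$.
\end{Prop}

\begin{proof}
Taking the $H^0$-component maps both $\cD I$ and $\cD I_Y$ onto the same graded space $\mathcal G$. This follows from Proposition \ref{Period} and $G_X=G_Y$.

The second map is injective. Indeed, the classes $\beta$ with all $d_i\ge0$ are Zariski dense, so the $H^0$-component of \eqref{form} determines $P$. The series $P_j(\nabla)I_Y$, with $P_j$ as in Proposition \ref{Gen}, are independent over $\QQ[z][\Gamma]$, because their constant terms are. So in each degree, $\mathcal G$ has dimension at least that of $H^*(X,\QQ)\otimes\QQ[z][\Gamma]$. By Lemma \ref{NefL} and Proposition \ref{Gen}, $\cD I$ has at most that dimension. Hence the first map is injective too. Every operator in $\cD$ which kills $I_Y$ therefore kills $I$.

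Let $S$ be a minimal non-face. Its primitive relation is a non-zero class $\gamma\in\Gamma$ with $D_i\cdot\gamma=1$ for $i\in S$ and $D_i\cdot\gamma\le0$ otherwise \cite{Ba}. The series $I_Y$, and hence $I-I_Y$, is killed by
$$
\prod_{i\in S}\nabla_{D_i}\ -\ Q^\gamma\prod_{i\notin S}\ \prod_{0\le k<-D_i\cdot\gamma}(\nabla_{D_i}-kz).
$$
Suppose that $Q^\beta\delta$ is a non-zero term of $I-I_Y$ with $c_1\cdot\beta$ minimal. Then $\beta\ne0$, and $\prod_{i\in S}(D_i+d_iz)\,\delta=0$ for every $S$. So each $S$ contains an index with $d_i=0$, and $\{i:d_i\ne0\}$ is a face. The $v_i$ in a face are independent and $\sum d_iv_i=0$. Thus $\beta=0$, a contradiction.
\end{proof}

By Theorem \ref{Jets} (3), each $I(C)$ now has the form \eqref{form}. We denote its polynomial by $P_C$. It is non-zero by Theorem \ref{Jets} (1), and
\begin{equation}\label{degP}
\deg P_C\ =\ \codim C+\sum_ie_i.
\end{equation}

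\section{Construction of the toric boundary}\label{Bdry}

In this section we use \eqref{star} to find linear factors of $P_C$, and then prove Theorem \ref{Main}.

\subsection{Zeros of $P_C$}
For a maximal face $\sigma$, the $D_i$ with $i\notin\sigma$ form a basis of $\Pic Y$, and the cone they span contains $\Nef(Y)$. In particular each $D_i$ is primitive, and two of the $D_i$ are proportional only if they are equal. Put
$$
[l]=\{i:D_i=D_l\},\qquad m_l=|[l]|.
$$
If $l$ is fixed, then $m_l=1$.

\begin{Lemma}\label{Wall}
For each $l$ there is a set $J_l$ of fixed indices, disjoint from $[l]$ and empty if $l$ is fixed, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $J_l\cup([l]\setminus\{l\})$ is a face;
\item some class $\beta$ has $d_l=0$, $d_i<0$ for $i\in J_l$, and $d_i>0$ for $i\notin J_l\cup[l]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $l$ is fixed, the $v_i$ with $i\ne l$ satisfy a linear relation with positive coefficients. This gives (b).

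Let $l$ be nef. Take a maximal face $\sigma$ which omits $l$. It contains the rest of $[l]$. Choose $\beta$ general subject to $d_l=0$ and $d_i>0$ for $i\notin\sigma\cup\{l\}$. Let $J_l=\{i:d_i<0\}\subset\sigma$. Then (a) and (b) hold. Since $\beta$ is non-negative on $\Nef(Y)$, no index in $J_l$ is nef. So they are all fixed by \eqref{star}.
\end{proof}

Using Lemma \ref{EffL}, choose an effective $\QQ$-divisor $B_i$ on $X$ of class $D_i$ for each fixed $i$. Put $Z_l=\bigcap_{i\in J_l}\Supp B_i$, which is $X$ if $J_l$ is empty.

\begin{Lemma}\label{Zero}
Let $C$ be a cylinder, and let $k\ge-e_l$ and $1\le\mu\le m_l$ be integers. Let $B'_1,\dots,B'_\mu$ be effective $\QQ$-divisors of class $D_l$ with $\ord_C(B'_a)>k$ for all $a$. Suppose that $Z_l\cap B'_1\cap\dots\cap B'_\mu$ has codimension at least $|J_l|+\mu$ in $X$. Then $(x_l-kz)^\mu$ divides $P_C$.
\end{Lemma}

\begin{proof}
Write $P_C=(x_l-kz)^\nu P'$ with $\nu$ maximal, and suppose $\nu<\mu$. Consider the integral classes $\beta$ with
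$$
d_l=k,\qquad d_i<-e_i\ \ (i\in J_l),\qquad d_i\ge0\ \ (i\notin J_l\cup[l]).
$$
They are Zariski dense in the hyperplane $x_l=k$, by Lemma \ref{Wall} (b) and since $D_l$ is primitive. Choose one with $P'(\beta,1)\ne0$. By \eqref{form}, the term of $I_\beta(C)$ in codimension $|J_l|+\nu$ is a non-zero multiple of $D_l^\nu\prod_{i\in J_l}D_i$. This class is non-zero by Lemma \ref{Wall} (a).

On the other hand, Theorem \ref{Jets} (2) shows that $I_\beta(C)$ is supported on $Z_l\cap B'_1\cap\dots\cap B'_\mu$. So it has no term in codimension less than $|J_l|+\mu$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
We use two known results.
\begin{itemize}
\item For each prime divisor $E$ over $X$ there is a cylinder $C$ with $\ord_C=\ord_E$ whose codimension is the log discrepancy of $E$ \cite{ELM}. So $(X,B)$ is log canonical as soon as $\codim C\ge\ord_C(B)$ for all cylinders.
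\item Let $(X,B)$ be log canonical with $K_X+B\sim0$, where $B$ is a sum of $n+\rho$ non-zero effective integral divisors. Then $X$ is toric and these divisors are its invariant prime divisors \cite[Theorem 1.2]{BMSZ}.
\end{itemize}

\subsubsection*{Step 1: the fixed divisors}
Let $l$ be fixed. By Lemma \ref{Zero} with $\mu=1$, the form $x_l-kz$ divides $P_C$ for every integer $k$ with $-e_l\le k<\ord_C(B_l)$. As $l$ and $k$ vary, these forms are pairwise coprime. The remaining indices are nef by \eqref{star}, so they have $e_i=0$. Hence by \eqref{degP},
$$
R_C\ :=\ P_C\Big/\prod_{i=1}^N\prod_{k=1}^{e_i}(x_i+kz)
$$
is a non-zero polynomial of degree $\codim C$. It is divisible by
\begin{equation}\label{fac1}
\prod_{l\text{ fixed}}\ \ \prod_{0\le k<\ord_C(B_l)}(x_l-kz).
\end{equation}
Comparing degrees, we see that $(X,\sum_{l\text{ fixed}}B_l)$ is log canonical. Also, the constant term of \eqref{form} gives
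\begin{equation}\label{class}
[C]\ =\ R_C(D,z).
\end{equation}

Let $l$ be fixed and $\epsilon>0$ small and rational. The pair $(X,(1-\epsilon)B_l)$ is klt, and $D_l-K_X-(1-\epsilon)B_l\equiv-K_X+\epsilon D_l$ is ample. By Kawamata--Viehweg vanishing, $H^{>0}(X,D_l)=0$. The same argument applies on $Y$. As the Chern classes agree,
$$
h^0(X,D_l)=\chi(X,D_l)=\chi(Y,D_l)=1.
$$
So we may take the $B_l$ to be integral, and we do so from now on. Since their sum is log canonical, $Z_l$ has codimension $|J_l|$ for every $l$.

\subsubsection*{Step 2: a vanishing theorem}
We claim that for a face $\tau$ and a line bundle $M\in\Nef(Y)$,
\begin{equation}\label{van}
H^{>0}\Big(X,\ M-\sum_{i\in\tau}D_i\Big)\ =\ 0.
\end{equation}
Since $\tau$ is a face, a small multiple of $-K_X$ can be written as $\sum_{i\notin\tau}\epsilon_iD_i$ with rational $0<\epsilon_i<1$. Let $\Delta$ be the sum of the divisors $(1-\epsilon_i)B_i$ over the fixed $i\notin\tau$. The pair $(X,\Delta)$ is klt by Step 1. The class
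$$
M-\sum_{i\in\tau}D_i-K_X-\Delta\ \equiv\ M+\sum_{i\notin\tau}\epsilon_iD_i+\sum_{i\notin\tau,\ i\text{ nef}}(1-\epsilon_i)D_i
$$
is ample by Lemma \ref{NefL}. So \eqref{van} follows from Kawamata--Viehweg vanishing.

\subsubsection*{Step 3: the nef divisors}
Let $l$ be nef. We prove by induction on $\mu$, for $0\le\mu\le m_l$, the following statement:
\begin{center}
$\mu$ general members $B'_1,\dots,B'_\mu$ of $|D_l|$ cut $Z_l$ in codimension $\mu$.
\end{center}
For $\mu\ge1$ this includes the assertion $|D_l|\ne\emptyset$. The case $\mu=0$ is trivial.

Assume that the statement holds up to $\mu$. Every subset of the $B'_a$ is again general. For each $k\ge0$, apply Lemma \ref{Zero} to those $B'_a$ with $\ord_C(B'_a)>k$. It follows that $R_C$ is divisible by
\begin{equation}\label{fac2}
\prod_{a=1}^\mu\ \prod_{0\le k<\ord_C(B'_a)}(x_l-kz)
\end{equation}
for every cylinder $C$.

Now suppose $\mu<m_l$. Let $\tau$ be the union of $J_l$ with $\mu$ elements of $[l]\setminus\{l\}$. It is a face by Lemma \ref{Wall} (a). Let $Z$ be the scheme-theoretic intersection of the $B_i$, $i\in J_l$, and of $B'_1,\dots,B'_\mu$. It is a complete intersection of codimension $|\tau|$ and class $\prod_{i\in\tau}D_i\neq0$.

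We claim that $Z$ is integral. Let $Z'$ be an irreducible component, regarded as a cylinder in $J_0X=X$. By \eqref{fac1} and \eqref{fac2}, $R_{Z'}$ is divisible by $\prod_{i\in\tau}x_i$. Both polynomials have degree $|\tau|$, so \eqref{class} gives
$$
[Z']\ =\ \lambda\prod_{i\in\tau}D_i,\qquad\lambda\in\QQ_{>0}.
$$
Choose a maximal face $\sigma\supset\tau$ and multiply by the $D_i$ with $i\in\sigma\setminus\tau$. This shows that $\lambda$ is an integer. The numbers $\lambda$, weighted by the multiplicities of the components of $Z$, add up to $1$. So $Z$ is irreducible and generically reduced. Being Cohen--Macaulay, it is integral.

Twist the Koszul resolution of $\cO_Z$ by $D_l$ and apply \eqref{van} to the subsets of $\tau$. We find that $H^0(X,D_l)\to H^0(Z,D_l)$ is surjective, and that
$$
h^0(Z,D_l)\ =\ \sum_{\tau'\subset\tau}(-1)^{|\tau'|}\,\chi\Big(X,\ D_l-\sum_{i\in\tau'}D_i\Big).
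$$
The right-hand side can be computed on $Y$. There it is the Euler characteristic of a nef line bundle on a smooth projective toric variety, so it is positive. Since $Z$ is integral, a general section of $D_l$ does not vanish identically on $Z$. This completes the induction.

\subsubsection*{Step 4: conclusion}
For each nef $i$, let $B_i$ be a general member of $|D_i|$. By \eqref{fac1}, and by \eqref{fac2} with $\mu=m_l$, the polynomial $R_C$ is divisible by
$$
\prod_{i=1}^N\ \prod_{0\le k<\ord_C(B_i)}(x_i-kz).
$$
Therefore $\codim C\ge\sum_i\ord_C(B_i)$ for every cylinder, and $(X,\sum B_i)$ is log canonical. We have $K_X+\sum B_i\sim0$ and $N=n+\rho$. So $X$ is toric with invariant prime divisors $B_1,\dots,B_N$.

The rays of a smooth projective toric variety are determined by the map $\ZZ^N\to\Pic$ given by its invariant divisors. Thus $X$ and $Y$ have the same rays. The fan of a toric Fano manifold consists of the cones over the faces of the convex hull of the $v_i$. Hence $X\cong Y$, by an isomorphism under which $B_i$ corresponds to $D_i$. It induces the given map on cohomology, because the $D_i$ generate it. \qed

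\begin{Rmk}\label{noXu}
Lemma \ref{EffL} was used only for fixed $l$. If $Y$ has no small contraction, that case has a direct proof. The divisor $D_l$ is exceptional for an extremal ray of $\NE(Y)$. Its generator $\gamma$ is negative on $D_l$ and on no other $D_i$. By Proposition \ref{Equal}, the $H^2$-component of $I_\gamma$ is a non-zero multiple of $D_l$. By Lemma \ref{Bubble}, it is supported on the curves of class $\gamma$ in $X$. So $\gamma$ spans an extremal ray of $\NE(X)$, by Lemma \ref{NefL}. Its contraction is birational, because a supporting class has positive top power, and it contracts a divisor. The exceptional divisor is prime and negative on $\gamma$, so $D_l$ is a positive multiple of its class.
\end{Rmk}

\begin{Rmk}\label{limit}
Condition \eqref{star} enters in Lemma \ref{Wall}, and in Step 1 to show that $R_C$ is a polynomial. For a divisor $D_i$ which is neither nef nor fixed, I cannot exclude poles of $R_C$ along $x_i+kz=0$, and such poles would spoil the comparison of degrees. The bundle of lines in $\cO\oplus\cO(-1)\oplus\cO(-2)$ over $\PP^3$ is a toric Fano manifold which the theorem does not cover.
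\end{Rmk}

\section{Applications}\label{App}

Throughout this section, $Y$ is a toric Fano manifold satisfying \eqref{star}.

\begin{Cor}
Let $\omega$ be a K\"ahler form on $Y$ in the class $c_1(Y)$. Every integrable complex structure compatible with $\omega$ is biholomorphic to the toric one.
\end{Cor}

\begin{proof}
Such a structure has first Chern class $[\omega]$, so it is Fano by Kodaira's embedding theorem. It is symplectomorphic to $Y$, and Theorem \ref{Main} applies.
\end{proof}

\begin{Cor}
If one fibre of a smooth projective family of Fano manifolds over a connected base is isomorphic to $Y$, then every fibre is.
\end{Cor}

\begin{proof}
Parallel transport preserves the cohomology ring, the Chern classes and the Gromov--Witten invariants.
\end{proof}

Finally we return to fibre bundles, where the theorem gives a splitting criterion.

\begin{Cor}
Let $S$ be a smooth projective toric variety and $F$ a sum of line bundles on $S$, with $\PP(F)=Y$. Let $E$ be a vector bundle on $S$ with the same rank and Chern classes as $F$. If $\PP(E)$ is Fano, then $E\cong F$.
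\end{Cor}

\begin{proof}
There is an isomorphism of $H^*(S,\ZZ)$-algebras $H^*(\PP(F),\ZZ)\cong H^*(\PP(E),\ZZ)$ which matches the tautological classes. It preserves the Chern classes. By Fan's theorem \cite{F}, it also preserves the Gromov--Witten invariants. Theorem \ref{Main} realises it by an isomorphism $\PP(E)\cong\PP(F)$. This isomorphism preserves $\cO(1)$ and the line bundles pulled back from $S$. So it covers an automorphism $g$ of $S$ which acts trivially on $\Pic S$, and $E\cong g^*F\cong F$.
\end{proof}

\end{document}
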